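\documentclass[oneside,article]{memoir}

\usepackage{amsmath,amssymb,amsthm,thmtools,enumitem,tikz-cd,indentfirst}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalize,nosort]{cleveref}

\isopage[12]
\setlrmargins{*}{*}{1}
\checkandfixthelayout
\counterwithout{section}{chapter}
\setlist[enumerate]{label=(\arabic*)}

\declaretheorem[style=definition,within=section]{definition}
\declaretheorem[style=definition,numberlike=definition]{construction}
\declaretheorem[style=plain,numberlike=definition]{corollary}
\declaretheorem[style=plain,numberlike=definition]{lemma}
\declaretheorem[style=plain,numberlike=definition]{proposition}
\declaretheorem[style=plain,numberlike=definition]{theorem}
\Crefname{construction}{Construction}{Constructions}

\newcommand{\from}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Graph}{\mathsf{Graph}}
\newcommand{\sSet}{\mathsf{sSet}}
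\newcommand{\LL}{\mathsf{L}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ghom}[2]{\operatorname{hom}^{\otimes}(#1,#2)}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Finite complexes in discrete homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a simply connected finite complex has the homotopy type of a graph, in the sense of A-homotopy theory, only if it is contractible.
Consequently, the discrete Seifert--van Kampen theorem does not extend to all degrees at once, the discrete homotopy hypothesis and the suspension conjecture are false, and every finite simply connected graph that is not weakly contractible has nonzero discrete homology in infinitely many degrees.
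\end{abstract}

\section*{Introduction}

Discrete homotopy theory, or A-homotopy theory, assigns to a simple graph $X$ homotopy groups $A_n(X)$ \cite{BKLW,BBLL} and homology groups $H_n(X)$ \cite{BCW}, defined by mapping grids and hypercubes into $X$.
By a theorem of Carranza and Kapulkin \cite{CK24}, these are the ordinary homotopy and homology groups of a space $|X|$.
Two basic problems are to describe how $|X|$ behaves when graphs are glued, and to determine which spaces are of this form.

In degree one, both problems were addressed by Kapulkin and Mavinkurve \cite{KM23}.
They strengthened the Seifert--van Kampen theorem of \cite{BKLW} and used it to build, from any group presentation, a graph with the fundamental group of the presentation complex.
Following a program proposed in \cite{KM24}, Carranza and Kapulkin \cite{CK26} extended this to every finite range of degrees.
They showed that double mapping cylinders of graphs compute homotopy pushouts through degree $n$ when their length is large compared to $n$, and deduced that graphs model all homotopy $n$-types.
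Wille \cite{Wil} then constructed Eilenberg--Mac Lane graphs, and graphs with any prescribed sequence of homotopy groups.

These results point to a statement with no restriction on the degree.
It is known as the \emph{discrete homotopy hypothesis} \cite{CK26}, and asserts that $X\mapsto|X|$ is an equivalence between the homotopy theories of graphs and of spaces.
Its analogue for directed graphs is a theorem \cite{EIXYZ}.
A related prediction, the \emph{suspension conjecture} \cite[Conj.~4.3]{EKK}, says that a suspension of fixed length shifts discrete homology in all degrees.

In the present paper we disprove both conjectures.
We show that no sphere $S^d$ with $d\geq2$ is a homotopy retract of $|X|$ for any graph $X$, finite or infinite.
The same is true of every simply connected finite complex that is not contractible (\cref{thm:finite}).
The reason is that every map from $|X|$ to a finite-dimensional complex is zero on $v_n$-periodic homotopy groups, at all primes and for all $n\geq1$ (\cref{thm:periodic}).

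After collecting the results that we quote in \cref{sec:prelim}, we show in \cref{sec:bipartite} that periodic classes in $|X|$ can be represented using certain bipartite graphs that approximate a sphere (\cref{thm:approx}).
The tool is a version of Lov\'asz's complex $\mathrm{Hom}(K_2,-)$ from the theory of graph colorings \cite{BK}; for related calculations of its fundamental group, see \cite{Mat}.

In \cref{sec:rounding} we introduce \emph{thin} maps.
These are maps to a sphere that are invariant under a finite group, vary slowly in each coordinate, and vanish when all coordinates have modulus at least one.
A thin map can be contracted in a graph by rounding all of its coordinates at once.
Miller's theorem on the Sullivan conjecture \cite{Mil} carries this conclusion over to the orbit space (\cref{thm:rounding}).

We then construct in \cref{sec:transfer} thin maps that detect periodic classes (\cref{thm:thin}).
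The construction iterates a transfer map and relies on the Kahn--Priddy theorem \cite{KP}; the idea of combining that theorem with periodic self-maps also appears in the work of Clausen and Mathew \cite{CM}.
Thinness comes from Parseval's identity, used as in the Hadamard matrix lower bound of discrepancy theory \cite{Spe}.

The main theorems are proven in \cref{sec:main}.
They imply that a finite simply connected graph is either weakly contractible or has homology in infinitely many degrees (\cref{cor:homology}).
This contrasts with the vanishing theorem for graphs without 3- and 4-cycles \cite{BGJW}, and it bears on the question, raised in \cite{JB}, of whether some notion of dimension controls the vanishing of discrete homology.

Finally, in \cref{sec:application}, we return to the two theorems of \cite{KM23}.
The Seifert--van Kampen theorem fails in high degrees already for suspensions of the $5$-cycle, whatever their length.
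A presentation complex has the homotopy type of a graph exactly when it is aspherical.
Our method does not locate the first degree in which gluing fails, and it does not settle the realization problem for finite complexes with arbitrary fundamental group.

\section{Preliminaries} \label{sec:prelim}

This section fixes notation and states the results that we use from the literature.
Spaces are compactly generated.
We write $E^+$ for the one-point compactification of $E$, and say that a map to a pointed space \emph{vanishes} where it takes the value $\ast$.

\subsection{The realization of a graph}

We follow the conventions of \cite{KM23}.
Graphs are simple and undirected, and graph maps may contract edges.
We write $I_m$ for the path with vertices $0,\ldots,m$, $C_m$ for the $m$-cycle, $\otimes$ for the box product, and $\ghom{-}{-}$ for its internal hom.
An A-homotopy is a graph map $X\otimes I_m\to Y$.

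Let $\square$ be the cube category with both connections.
The \emph{realization} $|X|$ of a graph $X$ is the geometric realization of the cubical set $k\mapsto\Graph(I_1^{\otimes k},X)$.

\begin{theorem}[\cite{CK24}] \label{thm:CK}
For a pointed graph $X$, there are natural isomorphisms $A_n(X)\cong\pi_n|X|$ and $H_n(X)\cong H_n(|X|;\ZZ)$. \qed
\end{theorem}

Taking box products of cubes gives a natural map $|X|\times|Y|\to|X\otimes Y|$.
In particular, A-homotopic maps have homotopic realizations, and there is an evaluation map $|\ghom{Y}{X}|\to\Map(|Y|,|X|)$.
By \cite[\S4]{KM23}, every pointed graph $X$ has a universal cover $\widetilde X\to X$, which is simply connected and induces isomorphisms on $A_n$ for $n\geq2$.

The category $\square$ is a strict test category \cite{Mal,BM}, and a cubical set is the homotopy colimit of its cubes \cite{Cis}.
Thus $\square^\op$ is homotopy sifted, and there is a natural equivalence
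\begin{equation} \label{eq:hocolim}
|X|\simeq\hocolim_{k\in\square^\op}\Graph(I_1^{\otimes k},X).
\end{equation}
Sifted homotopy colimits commute with finite products.
By the bar construction, they therefore commute with loop spaces of connected pointed spaces and preserve fiber sequences with connected base; see \cite[\S5.2.6]{Lur}.

\subsection{Periodic homotopy groups}

\begin{definition}
Let $p$ be a prime.
A \emph{$p$-primary self-map} is a pointed map $v\from\Sigma^qV\to V$, where $q\geq1$ and $V$ is a finite complex whose reduced integral homology is a finite $p$-group.
We write $v^t\from\Sigma^{qt}V\to V$ for its iterates, and also for their suspensions.
The \emph{periodic homotopy groups} of a pointed space $K$ are
\[
v^{-1}\pi_a(K;V)=\operatorname{colim}\bigl([\Sigma^aV,K]\xrightarrow{v^*}[\Sigma^{a+q}V,K]\xrightarrow{v^*}\cdots\bigr).
\]
\end{definition}

For $n\geq1$, the $v_n$-periodic homotopy groups are the case of a $v_n$-self-map of a complex of type $n$ \cite{HS}.
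The $v_0$-periodic homotopy groups are the rational homotopy groups.

\begin{theorem}[Barthel--Heuts--Meier \cite{BHM}] \label{thm:BHM}
A map of simply connected finite complexes that induces isomorphisms on $v_n$-periodic homotopy groups at $p$ for all $n\geq0$ is a $p$-local equivalence. \qed
\end{theorem}

\subsection{Group actions}

Let $G$ be a finite group.
A \emph{$G$-polyhedron} is a $G$-space admitting a finite invariant triangulation.
Representation spheres are pointed $G$-polyhedra, and pointed $G$-polyhedra are closed under smash products.
We take $EG$ to be a contractible simplicial complex with a free $G$-action.

Suppose that $G$ freely permutes the cells of a regular CW complex $Q$.
A \emph{carrier} assigns to each closed cell of $Q$ a contractible subspace of a given $G$-space, compatibly with inclusions and with the action.
By induction over the orbits of cells, there is a $G$-map sending each cell into its assigned subspace, and any two such maps are $G$-homotopic through such maps.
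We refer to this as the \emph{carrier lemma}.

Miller's theorem \cite[Thm.~A]{Mil} states that $\Map_*(BG,K)$ is weakly contractible for every finite group $G$ and every finite-dimensional CW complex $K$.
It has the following standard consequence.

\begin{lemma} \label{lem:miller}
Let $Y$ be a finite pointed $G$-CW complex and $K$ a finite-dimensional pointed CW complex.
A pointed map $Y/G\to K$ is null-homotopic if its composite with $(EG_+\wedge Y)/G\to Y/G$ is.
\end{lemma}
\begin{proof}
Consider the map $\Map(Y/G,K)\to\Map((EG\times Y)/G,K)$ for unpointed $Y$.
For $Y=G/H$ it is the map $K\to\Map(BH,K)$, which is a weak equivalence by Miller's theorem.
By induction over cells, it is a weak equivalence for all finite $Y$.
Passing to the fibers of restriction to the base point gives the pointed statement.
\end{proof}

Let $\mu_p\subseteq\CC$ be the group of $p$-th roots of unity.
The \emph{reduced transfer} $\Sigma^\infty B\mu_p\to S^0$ is the restriction of the transfer $\Sigma^\infty(B\mu_p)_+\to S^0$ to the fiber of the augmentation.

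\begin{theorem}[Kahn--Priddy \cite{KP}] \label{thm:KP}
The map $\Omega^\infty\Sigma^\infty B\mu_p\to\Omega_0^\infty S^0$ induced by the reduced transfer has a right homotopy inverse after localization at $p$. \qed
\end{theorem}

This is often stated for the symmetric group $\Sigma_p$.
The form above follows because $B\mu_p\to B\Sigma_p$ has a $p$-local stable section.

\section{Bipartite models of spheres} \label{sec:bipartite}

In this section, we associate a bipartite graph to each simplicial set.
A slowly varying function from the vertices of any bipartite graph to a polyhedron gives a graph map into this model, which is what \cref{sec:rounding} requires.
Our goal here is to show that these models suffice to represent periodic classes (\cref{thm:approx}).

\begin{definition}
The \emph{bipartite model} $\LL A$ of a simplicial set or simplicial complex $A$ has as vertices the pairs $(a,i)$, where $a$ is a vertex of $A$ and $i\in\ZZ/2$.
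There is an edge $(a,0)\sim(a',1)$ whenever $a$ and $a'$, possibly equal, lie in a common simplex.
We call $i$ the \emph{parity} of $(a,i)$.
\end{definition}

The functor $\LL\from\sSet\to\Graph$ has a right adjoint $\BB$, given by $(\BB Y)_n=\Graph(\LL\Delta^n,Y)$.
A vertex of $\BB Y$ is an ordered pair $ab$ of equal or adjacent vertices of $Y$.
A tuple of such pairs is a simplex when each first entry is equal or adjacent to each second entry.

We identify a finite poset $A$ with its nerve, so that $\sd A$ is the poset of nonempty chains in $A$.
The second part of the next lemma adapts a standard argument about finite posets \cite[Ch.~2]{Bar}.

\begin{lemma} \label{lem:invariance} \leavevmode
\begin{enumerate}
\item If $g,h\from A\to A'$ are simplicial maps such that $g(a)$ and $h(a)$ lie in a common simplex for every vertex $a$, then $\LL g$ and $\LL h$ are A-homotopic. In particular, $\LL\Delta^n$ is contractible.
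\item For a finite poset $A$ and $i,j\geq0$, the projection $\LL\sd^i(A\times[j])\to\LL\sd^iA$ is an A-homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the graph map $(a,i)\mapsto(h(a),i+1)$ is adjacent to both $\LL g$ and $\LL h$.
Hence $\LL\Delta^n$ is A-homotopy equivalent to $\LL\Delta^0=I_1$.

For (2), call two maps of finite posets \emph{linked} if they are joined by a zigzag of comparable maps.
We claim that $\sd$ preserves this relation.
If $g\leq h$, we can pass from $g$ to $h$ through order-preserving maps by changing one value at a time, working down from the maximal elements.
So suppose that $g\leq h$ differ at one element.
Then $g(c)\cup h(c)$ is a chain for every chain $c$, and $c\mapsto g(c)\cup h(c)$ is comparable to both $\sd g$ and $\sd h$.
This proves the claim.
Now apply it $i$ times to the identity of $A\times[j]$ and the projection onto $A\times\{0\}$, and use (1).
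\end{proof}

\begin{construction}
Since each $|\LL\Delta^n|$ is contractible, we can choose maps $|\Delta^n|\to|\LL\Delta^n|$ compatible with face maps.
They give a natural map $\theta\from|A|_{\mathrm{fat}}\to|\LL A|$ from the realization of $A$ that ignores degeneracies.
Recall that $|A|_{\mathrm{fat}}\to|A|$ is a homotopy equivalence.
If $A$ is a finite poset, its nondegenerate simplices give a section of this equivalence.
We thus obtain a map $\theta\from|A|\to|\LL A|$ sending each simplex $\sigma$ into $|\LL\sigma|$.

If $A$ has a base vertex $\ast$, we collapse the contractible subcomplex $|\LL\{\ast\}|$ and obtain a pointed map
\[
\theta\from|A|\longrightarrow W(A)=|\LL A|/|\LL\{\ast\}|.
\]
\end{construction}

\begin{lemma} \label{lem:simply-connected}
If $Y$ is a simply connected graph, then $\BB Y$ is simply connected.
\end{lemma}
\begin{proof}
The assignment $a\mapsto aa$ takes paths in $Y$ to paths in $\BB Y$, and each vertex $ab$ is joined to $aa$.
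So $\BB Y$ is connected.

Consider an edge from $ab$ to $a'b'$.
The triangles
\[
\{ab,ab',a'b'\},\quad\{aa,ab,ab'\},\quad\{ab',b'b',a'b'\},\quad\{aa,ab',b'b'\},\quad\{b'b',a'b',a'a'\}
\]
give a homotopy from the path $(aa,ab,a'b',a'a')$ to the path $(aa,b'b',a'a')$.
Hence every loop in $\BB Y$ is homotopic to the image of a loop in $Y$.
By symmetry, the same path is also homotopic to $(aa,bb,a'a')$.
Every map $I_1\otimes I_1\to Y$, with values $a,b,a',b'$ in cyclic order, determines such an edge, so the image of its boundary is null-homotopic.
Since each loop in $Y$ can be contracted across a grid of such squares, the result follows.
\end{proof}

For the rest of this section, fix a $p$-primary self-map $v\from\Sigma^qV\to V$ and an integer $N\geq2$.

\begin{lemma} \label{lem:sifted}
Let $(B_k)$ be a $\square^\op$-diagram of simply connected pointed spaces with homotopy colimit $B$, and let $\beta\from S^N\wedge V\to B$ be a pointed map.
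For some $t$, the adjoint $\Sigma^{qt}V\to\Omega^NB$ of $\beta\circ(\id\wedge v^t)$ factors up to homotopy through $\hocolim_k\Omega^NB_k$.
\end{lemma}
\begin{proof}
Let $P_j$ be the homotopy colimit of the $j$-th Postnikov sections of the spaces $B_k$.
Then $P_1$ is contractible, and for $j\geq2$ we have a fiber sequence
\[
\hocolim_kK(\pi_jB_k,j)\longrightarrow P_j\longrightarrow P_{j-1}.
\]
The fiber is a sifted homotopy colimit of simplicial abelian groups, and hence a product of Eilenberg--Mac Lane spaces.
When $qt>\dim V$, the map $v^t$ is zero on reduced cohomology with any coefficients, so it kills every map from a suspension of $V$ to this fiber.
By induction on $j$, every map from a suspension of $V$ to $P_j$ is killed by a power of $v$.

Let $B'_k$ be the $(N-1)$-connected cover of $B_k$.
The fiber sequence $\hocolim_kB'_k\to B\to P_{N-1}$ shows that $\beta\circ(\id\wedge v^t)$ lifts to $\hocolim_kB'_k$ for some $t$.
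Finally,
\[
\Omega^N\hocolim_kB'_k\simeq\hocolim_k\Omega^NB'_k\simeq\hocolim_k\Omega^NB_k. \qedhere
\]
\end{proof}

\begin{theorem} \label{thm:approx}
Let $X$ be a pointed graph and $\beta\from S^N\wedge V\to|X|$ a pointed map.
There are a pointed finite poset $A$ triangulating $S^N$, an integer $t$, and a pointed map $g\from W(A)\wedge\Sigma^{qt}V\to|X|$ such that
\[
g\circ(\theta\wedge\id)\simeq\beta\circ(\id\wedge v^t).
\]
\end{theorem}
\begin{proof}
Since $\beta$ lifts up to homotopy to $|\widetilde X|$, we may assume that $X$ is simply connected.
The graphs $\ghom{I_1^{\otimes k}}{X}$ are A-homotopy equivalent to $X$.
By \cref{lem:simply-connected}, the simplicial sets $B_k=\BB\ghom{I_1^{\otimes k}}{X}$ therefore form a $\square^\op$-diagram of simply connected spaces.
These and all the mapping spaces below are pointed by constant maps, and natural transformations are understood to be homotopy coherent.

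For a finite poset $A$, put
\[
F(A)=\hocolim_i|\ghom{\LL\sd^iA}{X}|,
\]
with transition maps induced by $\sd^i$ of the last vertex map, as in the definition of Kan's functor $\Ex^\infty$.
By adjunction, $\Graph(\LL\sd^iA\otimes I_1^{\otimes k},X)=\sSet(A,\Ex^iB_k)$.
Thus \eqref{eq:hocolim} gives $F(A)\simeq\hocolim_k\sSet(A,\Ex^\infty B_k)$.
By \cref{lem:invariance}, all structure maps of the simplicial space $F(A\times[\bullet])$ are equivalences.
Exchanging two homotopy colimits, we obtain a natural equivalence
\begin{equation} \label{eq:F}
F(A)\simeq\hocolim_{j\in\Delta^\op}F(A\times[j])\simeq\hocolim_k\Map(|A|,|B_k|).
\end{equation}

On the other hand, evaluation and $\theta$ give a natural transformation
\begin{equation} \label{eq:eval}
F(A)\longrightarrow\hocolim_i\Map(|\LL\sd^iA|,|X|)\xrightarrow{\theta^*}\Map(|A|,|X|).
\end{equation}
When $A$ is a point, this is the equivalence $|\ghom{I_1}{X}|\to|X|$.
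By \eqref{eq:F}, it identifies $\hocolim_k|B_k|$ with $|X|$.

The functor $\Map(|-|,|X|)$ is the homotopy right Kan extension of its restriction to the posets $[j]$, and both it and $F$ send all maps between these posets to equivalences.
A natural transformation from $F$ to it is therefore determined by its component at a point.
It follows that \eqref{eq:eval} agrees, naturally in $A$, with the canonical map
\[
\hocolim_k\Map(|A|,|B_k|)\longrightarrow\Map\bigl(|A|,\hocolim_k|B_k|\bigr).
\]

Now take a pointed poset $A$ triangulating $S^N$, and pass to homotopy fibers of restriction to its base vertex.
We find that the canonical map $\hocolim_k\Omega^N|B_k|\to\Omega^N|X|$ factors through
\[
\theta^*\from\hocolim_i\Map_*(W(\sd^iA),|X|)\longrightarrow\Omega^N|X|.
\]
By \cref{lem:sifted}, so does the adjoint of $\beta\circ(\id\wedge v^t)$ for some $t$.
Since $\Sigma^{qt}V$ is a finite complex, it factors through some stage $i$, and $\sd^iA$ is the required poset.
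\end{proof}

\section{Thin maps and rounding} \label{sec:rounding}

In this section, we describe a class of maps to a sphere that become null-homotopic in its bipartite model.
The argument uses the fact that a graph map out of a box product only has to be checked one coordinate at a time.

Fix a prime $p$.
From now on $S^N=[0,1]^N/\partial[0,1]^N$, with the quotient $d$ of the $\ell^1$-metric.
We regard pointed maps on $S^N$ as maps on $\RR^N$ that vanish outside $(0,1)^N$.

\begin{definition} \label{def:thin}
Let a finite group $G$ act on $\CC^n$ through a homomorphism $G\to\mu_p^n$, where $n\geq1$, and let $T$ be a pointed $G$-polyhedron.
A $G$-invariant pointed map $f\from(\CC^n)^+\wedge T\to S^N$ is \emph{$\varepsilon$-thin} if:
\begin{enumerate}
\item $f(z,\tau)$ is $\varepsilon$-Lipschitz in each coordinate $z_i$; and
\item $f(z,\tau)=\ast$ whenever $\sum_i|z_i|^2\geq n$.
\end{enumerate}
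\end{definition}

For any invariant map $f$, we write $\overline f$ for the induced map on the orbit space.

\begin{theorem} \label{thm:rounding}
Let $A$ be a pointed finite poset triangulating $S^N$.
There is an $\varepsilon>0$ with the following property.
For every $\varepsilon$-thin map $f$, every finite pointed complex $V$, and every pointed map $g\from W(A)\wedge V\to K$ to a finite-dimensional CW complex, the composite $g\circ(\theta\overline f\wedge\id)$ is null-homotopic.
\end{theorem}
\begin{proof}
For $x\in|A|$, choose a vertex $\pi(x)$ at which the barycentric coordinate of $x$ is largest.
This coordinate is at least $1/(N+1)$.
By uniform continuity, there is a $\delta>0$ such that $\pi(x')$ is a vertex of the smallest simplex containing $x$ whenever $d(x,x')\leq\delta$.
Put $\varepsilon=\delta/5$.

Let $f\from(\CC^n)^+\wedge T\to S^N$ be $\varepsilon$-thin, and let $D\subseteq\CC$ be the closed disk of radius $\sqrt n$ about $0$.
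Put $P=D^n\times T$, and let $\partial P$ be the subspace where $\tau=\ast$ or some $z_i$ lies in $\partial D$.
Then $f$ factors through $P/\partial P$.
Choose a $\mu_p$-invariant triangulation of $D$ and a $G$-invariant triangulation of $T$ so fine that:
\begin{itemize}
\item every simplex of $D$ has diameter at most $1$; and
\item $f(c)$ has diameter at most $\delta$ for every closed cell $c$ of the product cell structure on $P$.
\end{itemize}

We first construct an A-homotopy.
Let $\Delta$ be the simplex with vertex set $\mu_p$, and consider the $G$-graph
\[
Z=(\LL D)^{\otimes n}\otimes(\LL\Delta)^{\otimes n}\otimes\LL T.
\]
A vertex of $Z$ consists of a triple $(z,\zeta,\tau)\in D^n\times\mu_p^n\times T$ and $2n+1$ parities.
For $0\leq k\leq2n$, define $z^{(k)}\in D^n$ by
\[
z^{(k)}_i=\begin{cases}z_i&\text{if }|z_i|\geq1,\\ \bigl(1-\frac{k}{2n}\bigr)z_i+\frac{k}{2n}\zeta_i&\text{if }|z_i|<1.\end{cases}
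\]
Define $H\from Z\otimes I_{2n}\to\LL A$ by sending the given vertex of $Z$, at time $k$, to the vertex $\pi f(z^{(k)},\tau)$ with parity equal to $k$ plus the sum of the given parities.

To see that $H$ is a graph map, note that every edge changes this parity.
An edge in a factor $\LL D$ or $\LL\Delta$ changes at most one coordinate of $z^{(k)}$.
Since $|z_i^{(k)}-z_i|\leq2$, that coordinate changes by at most $5$.
An edge in $I_{2n}$ changes each of the $n$ coordinates by at most $1/n$.
An edge in $\LL T$ moves $(z^{(k)},\tau)$ within a cell of $P$.
In each case $f(z^{(k)},\tau)$ moves by at most $\delta$, so the two values of $\pi$ lie in a common simplex.

The map $H$ is $G$-invariant.
By \cref{def:thin}(2), it takes values in $\LL\{\ast\}$ at time $2n$, and it does so at all times when $(z,\tau)\in\partial P$.

Next, we compare $H$ with $\theta f$.
For a cell $c=\sigma_1\times\cdots\times\sigma_n\times\sigma$ of $P$, the subgraph
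\[
Z_c=\LL\sigma_1\otimes\cdots\otimes\LL\sigma_n\otimes(\LL\Delta)^{\otimes n}\otimes\LL\sigma
\]
is contractible.
The carrier lemma gives a $G$-map $\iota\from EG\times P\to|Z|$ sending $EG\times c$ into $|Z_c|$.
Let $H_0$ denote $H$ at time $0$.
Then $H$ induces a $G$-invariant null-homotopy of $|H_0|\circ\iota$, as a map to $W(A)$, relative to $EG\times\partial P$.

By the choice of $\delta$, the set $\pi f(c)$ spans a simplex $\sigma_c$ of $A$.
For every $x\in c$, it is a face of the smallest simplex containing $f(x)$.
Use the carrier lemma to choose a $G$-invariant map $f'\from EG\times P\to|A|$ sending $EG\times c$ into $\sigma_c$.
Linear interpolation gives an invariant homotopy from $f'$ to $f$.
Both $\theta f'$ and $|H_0|\circ\iota$ send $EG\times c$ into $|\LL\sigma_c|$, so they are invariantly homotopic by the carrier lemma.
Since $\sigma_c=\{\ast\}$ for $c\subseteq\partial P$, these homotopies are constant on $EG\times\partial P$ after passing to $W(A)$.

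We have shown that $\theta f$ induces a null-homotopic map $(EG_+\wedge P/\partial P)/G\to W(A)$.
Now smash with $V$, compose with $g$, and apply \cref{lem:miller} to $Y=(P/\partial P)\wedge V$.
\end{proof}

\section{Thin maps from the transfer} \label{sec:transfer}

In this section, we construct arbitrarily thin maps that are essential on their orbit spaces (\cref{thm:thin}).
We start from a map with many variables and a Lipschitz constant that is polynomial in their number.
We then repeatedly spend a bounded number of these variables to multiply the order of the symmetry group by $p$.

Throughout, $v\from\Sigma^qV\to V$ is a fixed $p$-primary self-map.
We suppress permutations of smash factors.

\subsection{Split maps}

\begin{definition}
A pointed map $\nu\from Y\to S^a$ is \emph{$v$-split} if, for some $t$, the map $\id\wedge v^t\from S^a\wedge\Sigma^{qt}V\to S^a\wedge V$ factors up to homotopy through $\nu\wedge\id_V$.
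\end{definition}

Note that $\nu$ is $v$-split as soon as some composite $\nu\circ\nu'$ is.

\begin{lemma} \label{lem:closure}
If $\nu\from Y\to S^a$ and $g\from S^a\wedge Y'\to S^b$ are $v$-split, then so is $g\circ(\nu\wedge\id)$.
\end{lemma}
\begin{proof}
Since $\nu$ is $v$-split, some map $g\wedge v^t$ factors through $(g\circ(\nu\wedge\id))\wedge\id_V$.
We have $g\wedge v^t=(\id\wedge v^t)\circ(g\wedge\id_{\Sigma^{qt}V})$.
Since $g$ is $v$-split, a suspension of some $\id\wedge v^{t'}$ factors through $g\wedge\id_{\Sigma^{qt}V}$.
Together these give the required factorization of $\id\wedge v^{t+t'}$.
\end{proof}

\begin{lemma} \label{lem:polynomial}
There are $N\geq2$ and constants $C,\gamma$ with the following property.
For every $s\geq1$ there are a pointed polyhedron $T$ and a $v$-split map $\alpha\from S^s\wedge T\to S^N$ that is $Cs^\gamma$-Lipschitz in each of the $s$ coordinates of $S^s$.
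\end{lemma}
\begin{proof}
By Spanier--Whitehead duality and the Freudenthal theorem, for large $N$ there are a finite complex $V'$ and maps $e\from V\wedge V'\to S^N$ and $c\from S^N\to V'\wedge V$ such that $(e\wedge\id_V)\circ(\id_V\wedge c)$ is homotopic to the symmetry isomorphism.
Choose $t$ with $qt\geq2N$, and put $\phi=e\circ(v^t\wedge\id_{V'})$.
Precomposing $\phi\wedge\id_V$ with $\id\wedge c$ gives a suspension of $v^t$, so $\phi$ is $v$-split.
We may write it as
\[
\phi\from S^N\wedge S^N\wedge M\longrightarrow S^N
\]
for a pointed polyhedron $M$.

After a homotopy, $\phi$ is $\kappa$-Lipschitz in each of its two sphere variables, for some $\kappa\geq1$.
Indeed, represent it by a map from $\RR^{2N}\times M$ to the round sphere in $\RR^{N+1}$, supported over a compact subset of $(0,1)^{2N}$.
Convolve in $\RR^{2N}$ with a smooth bump function of small support, and project back to the round sphere.
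Then compose with a Lipschitz pointed map of degree one to $S^N$.

Let $\alpha_0=\id_{S^N}$ and $\alpha_{i+1}=\phi\circ(\alpha_i\wedge\alpha_i\wedge\id_M)$.
The map $\alpha_i$ is $v$-split by \cref{lem:closure}.
It has $2^iN$ sphere coordinates and is $\kappa^i$-Lipschitz in each.
Given $s$, take the least $i$ with $2^i\geq s$ and absorb the surplus coordinates into $T$.
Then $\kappa^i\leq\kappa s^{\log_2\kappa}$.
\end{proof}

Let $\norm{\cdot}$ denote the maximum of the moduli of the coordinates of a complex vector.
For $x\in\RR$, let $\langle x\rangle=\max(0,\min(1,x))$.
Given finitely many maps $f_\zeta$ to a pointed space, at most one of which is nonvanishing at each point, we write $\bigvee_\zeta f_\zeta$ for the map that agrees with each $f_\zeta$ where $f_\zeta\neq\ast$ and vanishes elsewhere.

For $c\geq1$, put $h=p+2c+1$ and identify $\RR^h$ with $\RR^p\times\CC^c\times\RR$.
Distinct $\zeta,\zeta'\in\mu_p$ satisfy $|\zeta-\zeta'|\geq4/p$.
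Hence
\begin{equation} \label{eq:separated}
\text{if $w\in\CC^c$ and $\norm{w}\geq1$, then $p(\zeta-\zeta')w$ has a real coordinate of absolute value at least $1$.}
\end{equation}
Writing $[-]\from\RR^h\to S^h$ for the collapse map, we can therefore define
\[
\lambda\from(\RR^p\times\CC^c\times(\CC^c/\mu_p))^+\longrightarrow S^h,\qquad
\lambda(a,b,w)=\bigvee_{\zeta\in\mu_p}\bigl[\,a-(p,\ldots,p),\ b-p\zeta w,\ \langle2-\norm w\rangle\,\bigr].
\]

\begin{lemma} \label{lem:lambda}
For all sufficiently large $c$, the map $\lambda$ is $v$-split.
\end{lemma}
\begin{proof}
Let $E=\{w\in\CC^c:\norm w=1\}$ and let $J=E/\mu_p$, the $(2c-1)$-skeleton of $B\mu_p$.
The map $\lambda$ vanishes unless $1<\norm w<2$, so it factors through
\[
(\RR^p\times\CC^c\times(1,2)\times J)^+=\Sigma^h(J_+).
\]
On this space, \eqref{eq:separated} allows us to deform $p\zeta w$ linearly to $p\zeta w/\norm w$.
Over each point of $J$, the resulting map collapses onto $p$ disjoint parallel cubes, indexed by the fiber of $E\to J$, and then forgets the index.
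This is, up to sign, the transfer of the covering $E\to J$ followed by $E_+\to S^0$.

The space $(\CC^c/\mu_p)^+$ is the unreduced suspension of $J$, and its collapse map to $\Sigma(J_+)$ is stably the fiber of the augmentation $\Sigma(J_+)\to S^1$.
So $\lambda$ represents, up to sign, the $h$-fold suspension of the reduced transfer restricted to $J$.

Let $DV$ be the Spanier--Whitehead dual of $V$.
Fix $t$ so large that $\Sigma^{qt}V\wedge DV$ is the suspension spectrum of a connected finite complex.
This spectrum has $p$-primary torsion homology.
By \cref{thm:KP}, the map $\Sigma^{qt}V\wedge DV\to S^0$ adjoint to $v^t$ lifts along the reduced transfer, and by compactness it lifts to $J$ for large $c$.
Dualizing back, $v^t$ factors stably through $\lambda\wedge\id_V$.
With $t$ fixed, we may increase $c$ until $h\geq qt+\dim V+2$.
The Freudenthal theorem then realizes this factorization by maps of spaces.
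\end{proof}

\subsection{Enlarging the symmetry group}

Fix $N$, $C$, and $\gamma$ as in \cref{lem:polynomial}, and $c$ and $h$ as in \cref{lem:lambda}.
A finite abelian group $G$ acts on the space $\CC^G$ of functions by translation.

\begin{definition}
A \emph{$G$-family of type $(s,\ell,\Lambda,R)$} is a $G$-invariant pointed map
\[
f\from(\CC^G)^+\wedge S^s\wedge T\longrightarrow S^N,
\]
where $T$ is a pointed $G$-polyhedron and $G$ acts trivially on $S^s$, such that:
\begin{enumerate}
\item $f(u;y;\tau)$ is $\ell$-Lipschitz in each of the $s$ coordinates of $y$;
\item it is $\Lambda$-Lipschitz in $u$ with respect to $\norm{\cdot}$, and vanishes when $\norm u\geq R$; and
\item $\overline f$ is $v$-split.
\end{enumerate}
\end{definition}

\begin{proposition} \label{prop:step}
If there is a $G$-family of type $(s+h,\ell,\Lambda,R)$, then there is a $(G\times\mu_p)$-family of type $(s,\ell,\Lambda+(p^2+1)\ell,R+2)$.
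\end{proposition}
\begin{proof}
Let $f$ be the given family.
Write elements of $\CC^{G\times\mu_p}$ as tuples $u=(u_\zeta)_{\zeta\in\mu_p}$ with $u_\zeta\in\CC^G$.
Define $1$-Lipschitz, $G$-invariant functions of $u$ by
\[
\chi_\zeta=\langle R+1-\norm{u_\zeta}\rangle\qquad\text{and}\qquad\psi=\langle R+2-\norm u\rangle.
\]
Let $T'=T\wedge(\RR^p\times\CC^c\times\CC^c)^+$, with new coordinates $(a,b,w)$.
Here $G$ acts on $T$ only, and $\mu_p$ acts by multiplication on $w$ only.
For $y\in\RR^s$ and $\zeta\in\mu_p$, put
\[
f_\zeta=f\Bigl(u_\zeta\,;\ a-p(\chi_{\zeta\xi})_{\xi\in\mu_p},\ \ b-p\zeta w,\ \ \psi\cdot\langle2-\norm w\rangle,\ \ y\,;\ \tau\Bigr).
\]

We claim that at most one $f_\zeta$ is nonvanishing at each point.
Suppose that $f_\zeta\neq\ast$ and $f_{\zeta'}\neq\ast$ with $\zeta\neq\zeta'$.
Then $\chi_\zeta=1$, and all the real arguments of both terms lie in $(0,1)$.
In particular, corresponding arguments differ by less than $1$, and $\psi\cdot\langle2-\norm w\rangle<1$.
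By \eqref{eq:separated} we have $\norm w<1$, so $\psi<1$.
Hence some $\chi_\xi$ is $0$.
The element $\omega=\zeta'/\zeta$ generates $\mu_p$, and $\chi$ takes both values $0$ and $1$, so $|\chi_{\omega\xi}-\chi_\xi|\geq1/p$ for some $\xi$.
Then one of the first $p$ real arguments of the two terms differs by at least $1$, a contradiction.

We may thus define $f'=\bigvee_\zeta f_\zeta$.
It vanishes when $\norm u\geq R+2$, when $\norm w\geq2$, and when $(a,b)$ lies outside a bounded set.
It is therefore a pointed map on $(\CC^{G\times\mu_p})^+\wedge S^s\wedge T'$.
The group $G$ preserves each $f_\zeta$, and $\mu_p$ permutes them, so $f'$ is invariant.

Each $f_\zeta$ is $\ell$-Lipschitz in each coordinate of $y$, and $(\Lambda+p^2\ell+\ell)$-Lipschitz in $u$.
The same bounds hold for $f'$.
Indeed, suppose different terms are nonvanishing at the two ends of a line segment.
By connectedness, all terms vanish at some point of the segment, and we can apply the triangle inequality there.

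Finally, restrict $f'$ to the subspace on which all $u_\zeta$ equal a common value $u_1$.
If $\norm{u_1}\geq R$, all terms vanish.
Otherwise $\psi$ and all $\chi_\zeta$ equal $1$.
In both cases,
\[
f'=f(u_1;\lambda(a,b,w),y;\tau).
\]
On the orbit space of this subspace, $\overline{f'}$ is therefore $\overline f\circ(\id\wedge\lambda)$.
This map is $v$-split by \cref{lem:closure,lem:lambda}, and hence so is $\overline{f'}$.
\end{proof}

\begin{theorem} \label{thm:thin}
For every $\varepsilon>0$, there is an $\varepsilon$-thin map $f$ to $S^N$ such that $\overline f$ is $v$-split.
\end{theorem}
\begin{proof}
Let $j\geq1$ and $\ell=C(jh+2)^\gamma$.
Apply \cref{lem:polynomial} with $s=jh+2$, and regard the first two coordinates as a complex variable.
This gives a family of type $(jh,\ell,2\ell,2)$ for the trivial group.
Applying \cref{prop:step} $j$ times, we obtain a family $f$ for $G=\mu_p^j$ of type $(0,\ell,\Lambda,R)$, where
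\[
\Lambda=(2+j(p^2+1))\ell\qquad\text{and}\qquad R=2j+2.
\]

Let $n=p^j$, and let $\rho_1,\ldots,\rho_n\from G\to\mu_p$ be the characters of $G$.
Introduce coordinates $z\in\CC^n$ on $\CC^G$ by
\[
u=\frac{R}{\sqrt n}\sum_{i=1}^nz_i\rho_i.
\]
Then $G$ acts on $z_i$ through $\rho_i$, and $f$ is $(\Lambda R/\sqrt n)$-Lipschitz in each $z_i$.
By Parseval's identity,
\[
\norm u^2\geq\frac1n\sum_{g\in G}|u(g)|^2=\frac{R^2}{n}\sum_{i=1}^n|z_i|^2,
\]
so $f$ vanishes when $\sum_i|z_i|^2\geq n$.
Thus $f$ is $(\Lambda R/p^{j/2})$-thin.
Since $\Lambda R$ grows polynomially in $j$, this constant is less than $\varepsilon$ for large $j$.
\end{proof}

\section{Maps from graphs to finite-dimensional complexes} \label{sec:main}

We now combine the results of the three preceding sections.
We first prove a statement about periodic homotopy groups (\cref{thm:periodic}), and then specialize it to finite complexes (\cref{thm:finite}).

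\begin{theorem} \label{thm:periodic}
Let $X$ be a pointed graph, $K$ a finite-dimensional pointed CW complex, and $r\from|X|\to K$ a pointed map.
For every prime $p$ and every $p$-primary self-map $v\from\Sigma^qV\to V$, the homomorphism
\[
r_*\from v^{-1}\pi_*(|X|;V)\longrightarrow v^{-1}\pi_*(K;V)
\]
is zero.
\end{theorem}
\begin{proof}
Let $N$ be the integer associated to $v$ in \cref{lem:polynomial}.
Any class in the source is represented by a map $\beta\from S^N\wedge\Sigma^aV\to|X|$ with $a\geq0$.
Apply \cref{thm:approx} to the self-map $\Sigma^av$.
After replacing $\beta$ by its composite with a power of $v$, and increasing $a$ accordingly, we have $\beta\simeq g\circ(\theta\wedge\id)$ for some $g\from W(A)\wedge\Sigma^aV\to|X|$.

Take $\varepsilon$ as in \cref{thm:rounding} for this poset $A$, and an $\varepsilon$-thin map $f$ as in \cref{thm:thin}.
Applying \cref{thm:rounding} to $r\circ g$, we find that $r\circ\beta\circ(\overline f\wedge\id)$ is null-homotopic.
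Since $\overline f$ is $v$-split, $r\circ\beta\circ(\id\wedge v^t)$ is null-homotopic for some $t$.
\end{proof}

To apply this, we need nonzero periodic classes.
The next lemma supplements \cref{thm:BHM} with a classical argument for the rationally nontrivial case.

\begin{lemma} \label{lem:nonzero}
Let $K$ be a simply connected finite complex that is not contractible.
Then $v^{-1}\pi_*(K;V)\neq0$ for some prime $p$ and some $p$-primary self-map $v$.
\end{lemma}
\begin{proof}
If $K$ is rationally trivial, choose $p$ such that $K$ is not $p$-locally contractible, and apply \cref{thm:BHM} to $K\to\ast$.

Otherwise, let $K'\to K$ be the principal torus bundle that kills the free part of $\pi_2K$.
Then $K'$ is a simply connected finite complex with finite $\pi_2$ and the same periodic homotopy groups as $K$.
It is rationally nontrivial, since the classifying space of a nontrivial torus has infinite-dimensional rational cohomology.
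By the rational Hurewicz theorem, there is a map $\beta\from S^d\to K'$ with $d\geq3$ that is nonzero in rational homology.
As $K'$ is finite, there is a stable map $K'\to S^d$ whose composite with $\beta$ has nonzero degree.
Choose an odd prime $p$ not dividing this degree.

Let $V=S^{2p}\cup_pe^{2p+1}$.
Adams \cite[Thm.~1.7 and \S12]{Ada} constructed a stable self-map $v\from\Sigma^{2p-2}V\to V$ such that, for each $t\geq1$, the composite $\alpha_t$ of the inclusion of the bottom cell, $v^t$, and the collapse onto the top cell has order $p$.
By the Freudenthal theorem, $v$ is a map of spaces.
The class $\alpha_1$ desuspends to an element of order $p$ in $\pi_{2p}S^3$, which extends to a map $\overline\alpha\from V\to S^3$.
The stable $(2p-2)$-stem has no $p$-torsion, so $\overline\alpha$ agrees stably with $v$ followed by the collapse map.
Hence $\overline\alpha\circ v^t$ restricts stably to $\alpha_{t+1}$ on the bottom cell.
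By the choice of $p$, the map $\beta\circ\Sigma^{d-3}(\overline\alpha\circ v^t)$ is stably essential for all $t$.
\end{proof}

\begin{theorem} \label{thm:finite}
A simply connected finite complex is a homotopy retract of the realization of a graph if and only if it is contractible.
\end{theorem}
\begin{proof}
If $K$ is a homotopy retract of $|X|$, then the retraction is surjective on all periodic homotopy groups.
These groups therefore vanish for $K$ by \cref{thm:periodic}, and $K$ is contractible by \cref{lem:nonzero}.
For the converse, take $X=I_0$.
\end{proof}

\begin{corollary}
For $d\geq2$, there is no graph $X$ with $|X|\simeq S^d$.
In particular, the discrete homotopy hypothesis is false. \qed
\end{corollary}

\begin{corollary} \label{cor:homology}
Let $X$ be a finite simply connected graph.
Either $A_n(X)=0$ for all $n$, or $H_n(X)\neq0$ for infinitely many $n$.
\end{corollary}
\begin{proof}
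The groups $H_n(X)$ are finitely generated, since $X$ has finitely many cubes of each dimension.
If almost all of them vanish, then the simply connected space $|X|$ is homotopy equivalent to a finite complex.
It is then contractible by \cref{thm:finite}.
\end{proof}

\section{Application: gluing and graphs with prescribed homotopy type} \label{sec:application}

In this last section, we draw the consequences for the Seifert--van Kampen theorem and for the construction of graphs from group presentations in \cite[\S\S5--6]{KM23}.

The \emph{suspension} $\Sigma_mY$ of length $m$ is obtained from $Y\otimes I_m$ by collapsing $Y\otimes\{0\}$ and $Y\otimes\{m\}$ to two vertices, called the poles.
Let $m\geq3$.
Let $X_1$ and $X_2$ be the two induced subgraphs of $\Sigma_mC_5$ obtained by deleting one pole, and let $X_0=X_1\cap X_2$.
We have a pushout square of graphs:
\[
\begin{tikzcd}
X_0\arrow[r]\arrow[d]\arrow[dr,phantom,"\ulcorner" description,very near end]&X_1\arrow[d]\\
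X_2\arrow[r]&\Sigma_mC_5
\end{tikzcd}
\]
The poles are at distance $m$, so every map $I_1^{\otimes k}\to\Sigma_mC_5$ with $k<m$ factors through $X_1$ or $X_2$.
For $k=2$, this is the net resolution condition of \cite{KM23} in its strongest form.
The next result shows that no such condition on cubes of bounded dimension yields a Seifert--van Kampen theorem in all degrees.

\begin{theorem}
Let $m\geq3$.
\begin{enumerate}
\item The realization of the square above is not a homotopy pushout. In fact, the homotopy pushout of $|X_1|\leftarrow|X_0|\to|X_2|$ is not the homotopy type of any graph.
\item We have $H_{k+1}(\Sigma_mC_5)\not\cong H_k(C_5)$ for some $k\geq1$, and for infinitely many $k$ if $m\geq4$. In particular, the suspension conjecture fails for every length $m\geq3$.
\end{enumerate}
\end{theorem}
\begin{proof}
The graphs $X_1$ and $X_2$ are cones, and hence contractible.
Moreover $|X_0|\simeq|C_5|\simeq S^1$, since $A_1(C_5)\cong\ZZ$ and the higher homotopy groups of $C_5$ vanish \cite[Thm.~1.1]{Lut}.
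The homotopy pushout is thus $S^2$, and (1) follows from \cref{thm:finite}.

The graph $\Sigma_mC_5$ is simply connected, because its realization has the same $2$-skeleton as $|X_1|\cup|X_2|\simeq S^2$.
By \cref{cor:homology}, it cannot have the homology of $S^2$.
If $m\geq4$, the $3$-skeleta also agree, so $H_2(\Sigma_mC_5)\cong\ZZ$.
Then \cref{cor:homology} gives infinitely many nonzero homology groups.
\end{proof}

The graph constructed in \cite[\S6]{KM23} has the fundamental group of a given presentation complex.
We can now say exactly when some graph has the entire homotopy type of that complex.

\begin{theorem}
A connected $2$-dimensional CW complex $K$ is homotopy equivalent to the realization of a graph if and only if it is aspherical.
\end{theorem}
\begin{proof}
Every $K(\pi,1)$ is realized by a graph \cite{Wil}.
If $K$ is not aspherical, its universal cover is homotopy equivalent to a nonempty wedge of $2$-spheres, and so has $S^2$ as a homotopy retract.
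By \cref{lem:nonzero}, the space $K$ then has a nonzero periodic homotopy group.
By \cref{thm:periodic}, no map $|X|\to K$ is a homotopy equivalence.
\end{proof}

The following questions remain open.
\begin{enumerate}
\item Is every connected finite complex with the homotopy type of a graph aspherical, whatever its fundamental group?
\item What is the least $k>2$ with $H_k(\Sigma_mC_5)\neq0$? Our use of Miller's theorem gives no upper bound.
\item Which infinite-dimensional spaces have the homotopy type of a graph?
\end{enumerate}

\begin{thebibliography}{EIXYZ26}

\bibitem[Ada66]{Ada} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966), 21--71.

\bibitem[BBLL06]{BBLL} E.~Babson, H.~Barcelo, M.~de~Longueville, and R.~Laubenbacher, \emph{Homotopy theory of graphs}, J. Algebraic Combin. \textbf{24} (2006), 31--44.

\bibitem[BK06]{BK} E.~Babson and D.~N. Kozlov, \emph{Complexes of graph homomorphisms}, Israel J. Math. \textbf{152} (2006), 285--312.

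\bibitem[BCW14]{BCW} H.~Barcelo, V.~Capraro, and J.~A. White, \emph{Discrete homology theory for metric spaces}, Bull. Lond. Math. Soc. \textbf{46} (2014), 889--905.

\bibitem[BGJW21]{BGJW} H.~Barcelo, C.~Greene, A.~S. Jarrah, and V.~Welker, \emph{On the vanishing of discrete singular cubical homology for graphs}, SIAM J. Discrete Math. \textbf{35} (2021), 35--54.

\bibitem[BKLW01]{BKLW} H.~Barcelo, X.~Kramer, R.~Laubenbacher, and C.~Weaver, \emph{Foundations of a connectivity theory for simplicial complexes}, Adv. in Appl. Math. \textbf{26} (2001), 97--128.

\bibitem[Bar11]{Bar} J.~A. Barmak, \emph{Algebraic topology of finite topological spaces and applications}, Lecture Notes in Math. 2032, Springer, 2011.

\bibitem[BHM21]{BHM} T.~Barthel, G.~Heuts, and L.~Meier, \emph{A Whitehead theorem for periodic homotopy groups}, Israel J. Math. \textbf{241} (2021), 1--16.

\bibitem[BM17]{BM} U.~Buchholtz and E.~Morehouse, \emph{Varieties of cubical sets}, Relational and algebraic methods in computer science, Lecture Notes in Comput. Sci. 10226, Springer, 2017, 77--92.

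\bibitem[CK24]{CK24} D.~Carranza and K.~Kapulkin, \emph{Cubical setting for discrete homotopy theory, revisited}, Compos. Math. \textbf{160} (2024); arXiv:2202.03516.

\bibitem[CK26]{CK26} D.~Carranza and K.~Kapulkin, \emph{Discrete homotopy hypothesis for $n$-types}, arXiv:2602.19293.

\bibitem[Cis06]{Cis} D.-C. Cisinski, \emph{Les pr\'efaisceaux comme mod\`eles des types d'homotopie}, Ast\'erisque \textbf{308} (2006).

\bibitem[CM17]{CM} D.~Clausen and A.~Mathew, \emph{A short proof of telescopic Tate vanishing}, Proc. Amer. Math. Soc. \textbf{145} (2017), 5413--5417.

\bibitem[EKK26]{EKK} S.~Ebel, K.~Kapulkin, and N.~Kershaw, \emph{Discrete homology computations by reduction to zero differentials}, arXiv:2608.04262.

\bibitem[EIXYZ26]{EIXYZ} B.~Eldridge, S.~O. Ivanov, X.~Xu, S.-T. Yau, and M.~Zhang, \emph{The discrete homotopy hypothesis for directed graphs}, arXiv:2605.04959.

\bibitem[HS98]{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. \textbf{148} (1998), 1--49.

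\bibitem[JB26]{JB} S.~S. Jamil and M.~Behrens, \emph{Quasimonophobic graphs and degree spectral sequences in discrete cubical homology}, arXiv:2605.03894.

\bibitem[KP78]{KP} D.~S. Kahn and S.~B. Priddy, \emph{The transfer and stable homotopy theory}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978), 103--111.

\bibitem[KM23]{KM23} K.~Kapulkin and U.~Mavinkurve, \emph{The fundamental group in discrete homotopy theory}, arXiv:2303.06029.

\bibitem[KM24]{KM24} K.~Kapulkin and U.~Mavinkurve, \emph{Homotopy $n$-types of cubical sets and graphs}, arXiv:2408.05289.

\bibitem[Lur17]{Lur} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lut21]{Lut} B.~Lutz, \emph{Higher discrete homotopy groups of graphs}, Algebr. Comb. \textbf{4} (2021), 69--88.

\bibitem[Mal09]{Mal} G.~Maltsiniotis, \emph{La cat\'egorie cubique avec connexions est une cat\'egorie test stricte}, Homology Homotopy Appl. \textbf{11} (2009), 309--326.

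\bibitem[Mat12]{Mat} T.~Matsushita, \emph{Fundamental groups of neighborhood complexes}, arXiv:1210.2803.

\bibitem[Mil84]{Mil} H.~Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. \textbf{120} (1984), 39--87; correction, \textbf{121} (1985), 605--609.

\bibitem[Spe85]{Spe} J.~Spencer, \emph{Six standard deviations suffice}, Trans. Amer. Math. Soc. \textbf{289} (1985), 679--706.

\bibitem[Wil26]{Wil} G.~Wille, \emph{Eilenberg--MacLane spaces in A-homotopy theory}, arXiv:2610.03497.

\end{thebibliography}

\end{document}
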